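\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{Main}{Main Result}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\pv}{\operatorname{p.v.}}
\newenvironment{pf}{\par\noindent\textsl{Proof:}}{\qed\par\medskip}

\begin{document}

\title{Optimal Regularity at the Crack-Tip for the Mumford-Shah problem}
\author{Claude}
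\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $a_0=0.389\ldots<a_1<a_2<\dots$ be the positive solutions of
$$
\pi\cot(\pi a)=\frac1{a+1}+\frac1{a+2}.
$$
We show that if $(u,\Gamma)$ minimizes $\int|\nabla u|^2+\HH^1(\Gamma)$ in a planar domain, then $\Gamma$ is $C^{2,a_0}$ up to a crack-tip, and that this exponent is optimal. Near its tip a crack is either straight or leaves its tangent at order exactly $2+a_k$ for some $k$, and every $k$ occurs. The examples are obtained by proving that every stationary crack-tip is an absolute minimizer in a small disc. In the presence of a fidelity term, $\Gamma$ is $C^{1,1}$ up to the tip for bounded data and $C^{2,a_0}$ for $C^{0,a_0}$ data.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

Given an open set $\Omega\subset\R^2$, a function $g\in L^\infty(\Omega)$ and $\lambda\ge0$, the functional of Mumford and Shah \cite{MS} is
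$$
J_\lambda(u,\Gamma;\Omega)=\int_{\Omega\setminus\Gamma}\big(|\nabla u|^2+\lambda(u-g)^2\big)\,dx+\HH^1(\Gamma\cap\Omega).
$$
For $\lambda>0$ it is a model of image segmentation. For $\lambda=0$ it is the energy of a brittle body with a crack $\Gamma$ in anti-plane shear.

The Mumford-Shah conjecture has recently been proved \cite{De,O}. The discontinuity set of a minimizer is thus a locally finite union of arcs, which end at triple junctions or at crack-tips. This paper determines how smooth the arcs are. The answer is decided at the crack-tips, where the Dirichlet energy and the length have the same scaling and remain coupled at every scale.

\subsection{Problem Setting.}

A \emph{minimizer} is a pair $(u,\Gamma)$ of locally finite energy, with $\Gamma$ relatively closed and rectifiable and $u\in W^{1,2}_{loc}(\Omega\setminus\Gamma)$, whose energy cannot be decreased by a compactly supported modification. There is no topological restriction on the competitors. We always take $\Gamma$ to be the support of $\HH^1\lfloor\Gamma$. We also use the equivalent formulation in $SBV$ (see \cite{AFP,DF}). There we write $J_0(v;U)$ for the energy, and $\Gamma_v$ for the support of the length measure on the jump set of $v$.

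We identify $\R^2$ with $\CC$ and write $z=x_1+ix_2=re^{i\phi}$. The model crack-tip is
$$
\Gamma_0=[0,\infty),\qquad u_0=\sqrt{\frac2\pi}\,r^{1/2}\cos(\phi/2),\quad 0<\phi<2\pi .
$$

\begin{definition}\label{def:tip}
A pair $(u,\Gamma)$ has a crack-tip at the origin if, for some disc $B$ centered there and some $\delta\in(0,1)$, the set $\Gamma\cap\overline B$ is an embedded $C^{1,\delta}$ arc from $0$ to $\partial B$, and $u\in W^{1,2}(B\setminus\Gamma)$. We parametrize the arc by arclength and rotate the coordinates so that
$$
\gamma(0)=0,\qquad \gamma'=e=e^{i\theta},\qquad\theta(0)=0 .
$$
The curvature is $\kappa=\theta'$. The superscript $+$ denotes traces from the side to which $ie$ points, and $-$ denotes traces from the other side.

The crack-tip is stationary if $u$ is harmonic in $B\setminus\Gamma$ with zero Neumann data on $\Gamma$, and
$$
\kappa=|\nabla u^-|^2-|\nabla u^+|^2,\qquad \lim_{z\to0}|z||\nabla u|^2=\frac1{2\pi}.
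$$
\end{definition}

These are the Euler-Lagrange conditions of $J_0$.

\subsection{Background.}

The analysis of crack-tips goes back to Bonnet \cite{B}, Bonnet and David \cite{BD} and David \cite{D}. Andersson and Mikayelyan \cite[Theorem 8.1]{AM} studied minimizers of $J_0$ with a connected crack that are $\epsilon$-close to the model. They obtained the point-wise estimate
\begin{equation}\label{AMest}
|x_2|\le C_\alpha\,\epsilon\,|x_1|^{2+\alpha}\quad\text{on }\Gamma,\qquad\text{for every }\alpha<a_0 .
\end{equation}
The exponents $a_k$ are theirs: in their notation $a_k=\alpha_{k+2}-3/2$. De Lellis, Focardi and Ghinassi \cite{DFG} gave another proof. It shows that the arc is $C^{2,\alpha}$ up to the tip for some $\alpha>0$, with vanishing curvature there. For $\lambda>0$, De Lellis and Focardi \cite[Theorem 1.3.3]{DF} proved $C^{1,\alpha}$ regularity for some $\alpha>0$.

These results bound the curvature from above. As far as we know, no lower bound has been proved for any minimizer, so it was open whether cracks are always smooth up to the tip.

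We will use the following known facts.

\begin{thm}\label{known}
\leavevmode
\begin{enumerate}
\item[(a)] \textup{(\cite[Theorem 1.1]{De} with \cite[Theorem 1.3.3]{DF}; also \cite{O}.)} Near each of its points, the discontinuity set of a minimizer of $J_\lambda$ is a $C^{1,\delta}$ arc, three such arcs meeting at $120^\circ$, or a crack-tip.
\item[(b)] \textup{(\cite{B,BD}; see \cite[Theorems 1.4.6 and 2.2.3]{DF} and \cite{DDF}.)} The pair $(u_0,\Gamma_0)$ minimizes $J_0$ in $\CC$. Up to rigid motions, sign and additive constants, it is the only minimizer in $\CC$ with $\nabla u\not\equiv0$ and with all but one of the components of $\Gamma$ in a compact set. Up to the same symmetries, it is the blow-up of any minimizer of $J_\lambda$ at a crack-tip.
\item[(c)] \textup{(\cite[Theorems 1.1 and 2.1]{DFG}.)} There are universal $\epsilon_0,\delta,C>0$ such that the following holds. If $(u,\Gamma)$ minimizes $J_0$ in $B_1$ and $\Gamma$ is within Hausdorff distance $\epsilon_0$ of a radius, then there is a crack-tip $p\in B_{1/16}$, and $\Gamma\cap B_{1/4}(p)$ is a single arc with $C^{1,\delta}$ norm at most $C$.
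\item[(d)] \textup{(\cite[Chapters 7 and 8]{AFP}.)} Suppose that $J_0(v;B_\rho(z))\le J_0(w;B_\rho(z))+\Lambda\rho^2$ for all discs in the domain and all compactly supported modifications $w$ of $v$ in them. Then there are $c,C>0$, depending on $\Lambda$, such that for $\rho\le c$ we have $J_0(v;B_\rho(z))\le C\rho$, and $\HH^1(\Gamma_v\cap B_\rho(z))\ge c\rho$ if $z\in\Gamma_v$. The jump set has full measure in $\Gamma_v$. If moreover $z\in\Gamma_v$, $\int_{B_\rho(z)}|\nabla v|^2\le c\rho$ and $\Gamma_v\cap B_\rho(z)$ lies within $c\rho$ of a line, then $\Gamma_v\cap B_{c\rho}(z)$ is a graph whose $C^{1,1/4}$ norm is bounded in terms of $\rho$ and $\Lambda$.
\end{enumerate}
\end{thm}

Part (a) is needed only in Corollary \ref{cor:arcs}.

\subsection{Main Results.}

\begin{Main}{\sc [Theorems \ref{thm:reg} and \ref{thm:eps}, Corollary \ref{cor:arcs}.]}
Let $(u,\Gamma)$ minimize $J_\lambda$, where $\lambda\ge0$ and $g\in L^\infty$. Then the arcs of $\Gamma$ are $C^{1,1}$ up to their end points in $\Omega$. If $\lambda=0$ or $g\in C^{0,a_0}$, they are $C^{2,a_0}$ up to their end points, and at each crack-tip there is $c\in\R$ with
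$$
\kappa(s)=c\,s^{a_0}+O(s^{1/2}).
$$
For $\lambda=0$, the estimate \eqref{AMest} holds with $\alpha=a_0$ in a disc of universal radius.
\end{Main}

The second result shows that the exponent is optimal, and lists all possible orders of contact between a crack and its tangent.

\begin{Main}{\sc [Theorem \ref{thm:order} and Corollary \ref{cor:examples}.]}
Near a crack-tip of a minimizer of $J_0$, the set $\Gamma$ is either a straight segment or a graph
$$
x_2=c\,x_1^{2+a_k}(1+o(1)),\qquad c\ne0,
$$
for some $k\ge0$. Every $k\ge0$ occurs for some minimizer. In particular, \eqref{AMest} is false for every $\alpha>a_0$, and a crack that is $C^\infty$ up to its tip is straight near the tip.
\end{Main}

We first construct the examples as solutions of the Euler-Lagrange conditions. That they are minimizers is a consequence of our third result.

\begin{Main}{\sc [Theorem \ref{thm:min}.]}
Every stationary crack-tip minimizes $J_0$ in some disc centered at the tip.
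\end{Main}

At regular points of $\Gamma$ the analogous statement was proved by Mora and Morini \cite{MM} with calibrations; for the obstruction to that method at a crack-tip see \cite{CP}. We prove the second and third results only for $\lambda=0$.

The proofs start from a local version of L\'eger's formula \cite{L}, which writes $(u_{x_1}-iu_{x_2})^2$ as an integral over $\Gamma$. The Neumann condition turns this formula into a single integral equation for $\kappa$. Its linear part is inverted by the Mellin transform, as in Kondrat'ev's theory of corners \cite{K}. The logarithmic mode that had to be excluded in \cite{AM,DFG} does not solve the linear equation. This gives the regularity (Section \ref{sec:reg}). Weighted estimates with polynomial dependence on the weight then give unique continuation from the tip, and a fixed point argument gives the examples (Section \ref{sec:order}).

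For the minimality (Sections \ref{sec:second} and \ref{sec:min}) we combine a second variation with a penalized problem. This strategy was used for regular discontinuity sets by Bonacini and Morini \cite{BM}, building on \cite{CMM}. Here the tip has to be allowed to move. We also avoid all boundary regularity by sending the boundary to infinity, where the theorem of Bonnet and David controls the energy.

\subsection{Notation and Conventions.}

We write $\partial=\frac12(\partial_1-i\partial_2)$ and
$$
\varphi=(2\partial u)^2,\qquad \sigma(s)=\big(|\nabla u^-|^2-|\nabla u^+|^2\big)(\gamma(s)).
$$
Rescaling by $r$ means passing to $u_r(z)=r^{-1/2}u(rz)$ and $\Gamma_r=\Gamma/r$. A crack-tip is \emph{normalized} if $B=B_2$ and $|\theta|\le1/10$. This can always be achieved by rescaling. We fix a smooth function $\zeta:[0,\infty)\to[0,1]$ with $\zeta=1$ on $[0,1/4]$ and $\zeta=0$ on $[1/2,\infty)$.

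A function $f$ on $(0,\infty)$ belongs to $L^2_b$, respectively $\cC_b$, if $x\mapsto e^{-bx}f(e^x)$ belongs to $L^2(\R)$, respectively to the space $C^{0,1/2}(\R)$ of bounded H\"older functions. The spaces on an interval $(0,\ell)$ are defined in the same way. If $|f|+s|f'|\le Cs^b$ then $f\in\cC_b$. The space $\cC_{1/2}(0,\ell)$ consists of the functions in $C^{0,1/2}[0,\ell]$ that vanish at $0$. For a polynomial $P$, $|P|$ is the largest modulus of a coefficient. Finally,
$$
Hf(s)=\pv\int_0^\infty\frac{f(t)}{s-t}\,dt,\qquad Tf(s)=\frac1{s^2}\int_0^s(s+t)f(t)\,dt,\qquad \cL=H-T .
$$
The operator $\cL$ is studied in the Appendix, which is independent of the rest of the paper.

\section{Preliminary Estimates.}

This section puts the Euler-Lagrange conditions in complex form.

\begin{lem}\label{lem:unfold}
Let $(u,\Gamma)$ have a crack-tip at the origin, and let $\Delta u=f\in L^\infty$ in $B\setminus\Gamma$, with zero Neumann data on $\Gamma$. Then $u^\pm\in C^{0,1/2}$, $u^+(0)=u^-(0)$, the function $\sigma$ is locally H\"older continuous for $s>0$, and near the tip
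$$
|\sigma(s)|\le Cs^{\delta/2-1},\qquad \nabla u=b\nabla u_0+O(|z|^{(\delta-1)/2})
$$
for some $b\in\R$. Here the branch cut of $u_0$ is placed along $\Gamma$.
\end{lem}
\begin{pf}
The map $w=\sqrt z$ opens the two sides of $\Gamma$ into the curve $t\mapsto t\sqrt{\gamma(t^2)/t^2}$. This curve is $C^{1,\delta}$, because its derivative is $e(t^2)/\sqrt{\gamma(t^2)/t^2}$. The function $U(w)=u(w^2)$ has bounded Laplacian and zero Neumann data on it. By Schauder theory $U$ is $C^{1,\delta}$ up to the curve, and $\nabla U(0)$ is horizontal. All the assertions follow from $\partial u=\partial U/(2w)$.
\end{pf}

In the situation of the lemma, we call the crack-tip \emph{stationary with data $(f,q)$} if $b=\pm1$ and $\kappa=\sigma+q$ with $q\in L^\infty$. Definition \ref{def:tip} is the case $f=q=0$.

\begin{lem}\label{lem:EL}
A crack-tip of a minimizer of $J_\lambda$ is stationary with data $(f,q)$, where $f=\lambda(u-g)$ and $|q|\le\lambda\|u-g\|_{L^\infty}^2$. If $g$ is continuous, then
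\begin{equation}\label{q}
q=\lambda(u^--u^+)(u^-+u^+-2g).
\end{equation}
The equation $\kappa=\sigma+q$ holds along every $C^{1,\delta}$ arc of $\Gamma$.
\end{lem}
\begin{pf}
Variations of $u$ give the Neumann problem. Near the tip $u\in L^p$ for all $p<\infty$, so the equation for $U$ shows that $u$ is bounded. Theorem \ref{known}(b) gives $b=\pm1$.

Near an interior point of an arc, write $\Gamma$ as a graph and extend $u^\pm$ across it as $C^1$ functions. Then perturb the graph, keeping these functions fixed. For a normal displacement $\nu$ in the direction $ie$, the first variation of $J_0$ is $\int(\sigma-\kappa)\nu\,ds$, in the sense of distributions. The fidelity term changes by the integral of $\lambda((u^--g)^2-(u^+-g)^2)$ over the signed region swept out. This gives the statements about $q$.
\end{pf}

The next lemma is the local form of L\'eger's formula.

\begin{lem}\label{lem:cauchy}
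For a normalized stationary crack-tip with data $(f,q)$,
\begin{equation}\label{dbar}
\bar\partial\varphi=\tfrac12\delta_0-\tfrac i2\,\sigma\bar e\,\HH^1\lfloor\Gamma+2f\,\partial u .
\end{equation}
Consequently, in $B_{|\gamma(1)|}$,
\begin{equation}\label{leger}
2\pi\varphi(z)=\frac1z-i\int_0^1\frac{\sigma(t)\bar e(t)}{z-\gamma(t)}\,dt+h(z),
\end{equation}
where $h\in C^{0,1/2}_{loc}$. If $f=0$ then $h$ is holomorphic.
\end{lem}
\begin{pf}
Off $\Gamma$ we have $\bar\partial\varphi=2f\partial u$. The Neumann condition gives $e^2\varphi^\pm=|\nabla u^\pm|^2$, so $\varphi^+-\varphi^-=-\sigma\bar e^2$. Also $2\pi z\varphi\to1$ as $z\to0$. Green's formula on the complement of $\Gamma\cup B_\rho$, with $\rho\to0$, gives \eqref{dbar}.

Since $|\gamma|$ is increasing, the function $h$ defined by \eqref{leger} satisfies $\bar\partial h=4\pi f\partial u=O(|z|^{-1/2})$ in $B_{|\gamma(1)|}$. The integral of $|z|^{-1/2}$ over any disc of radius $\rho$ is at most $C\rho^{3/2}$. Hence the Cauchy transform of $\bar\partial h$ is $C^{0,1/2}$.
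\end{pf}

\section{Linearization.}

Take the mean of the two traces of \eqref{leger} on $\Gamma$ by the Plemelj formula, and use $\im(e^2\varphi^\pm)=0$. For $0<s<1$ we obtain
\begin{equation}\label{neumann}
\pv\int_0^1\frac{\re W(s,t)}{s-t}\,\sigma(t)\,dt=\im\frac{e(s)^2}{\gamma(s)}+\im\big(e(s)^2h(\gamma(s))\big),
\end{equation}
where
$$
W(s,t)=e(s)^2\,\bar e(t)\,\frac{s-t}{\gamma(s)-\gamma(t)} .
$$
We restrict $\sigma$ to $(0,1)$ and extend it by zero. Since $\kappa=\sigma+q$, equation \eqref{neumann} is equivalent to
\begin{equation}\label{main}
\cL\sigma=Tq+R_1+R_2+R_3\qquad\text{on }(0,1),
\end{equation}
with
$$
R_1=\im\frac{e^2}\gamma-T\kappa,\qquad R_2=\int_0^1\frac{1-\re W(s,t)}{s-t}\,\sigma(t)\,dt,\qquad R_3=\im\big(e^2h(\gamma)\big).
$$

We estimate the remainders in two ways. Neither lemma uses the equation: they apply to any real functions $\kappa$ and $\sigma$, with $\gamma$ the curve of curvature $\kappa$, provided $|\theta|\le1/10$.

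\begin{lem}\label{lem:point}
Let $0<d\le1$ and $|\kappa|,|\sigma|\le As^{d-1}$ on $(0,1)$. Then
$$
|R_1|+|R_1'|+|R_2|+|R_2'|\le C_d(A^2+A^3)s^{2d-2},\qquad |\partial_sW|\le C_dAs^{d-1}.
$$
\end{lem}
\begin{pf}
We have
$$
W=\Big(\int_0^1e^{i\vartheta}d\tau\Big)^{-1},\qquad \vartheta=\theta(t+\tau(s-t))+\theta(t)-2\theta(s).
$$
Let $\omega=\sup_\tau|\vartheta|$. Then $\omega\le2/5$ and $\omega\le CA|s-t|s^{d-1}$. Since $t+\tau(s-t)\ge\tau s$, we also have $|\partial_s\vartheta|\le CAs^{d-1}$, which gives the bound on $\partial_sW$. By Taylor's formula, the function $W_2=W-1+i\int_0^1\vartheta\,d\tau$ satisfies
$$
|W_2|\le C\omega^2,\qquad|\partial_sW_2|\le C\omega As^{d-1}.
$$
Thus $W_2/(s-t)$ and its derivative in $s$ are bounded by $CA^2s^{2d-2}$. The kernel of $R_2$ is $-\re W_2/(s-t)$, and $\|\sigma\|_{L^1}\le CA$. At $t=0$ we have $\int_0^1\vartheta\,d\tau=-sT\kappa$, so $R_1=\im W_2(s,0)/s$.
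\end{pf}

In the second estimate the dependence on the weight matters. Put
$$
b_n=n-\tfrac14,\qquad m_n=\|\kappa\|_{L^2_{b_n}(0,1)}=\|s^{-n-1/4}\kappa\|_{L^2(0,1)} .
$$
The sequence $m_n$ is non-decreasing, and it is log-convex by H\"older's inequality. By Lemma \ref{lem:zeros}, $b_n<a_n<b_{n+1}$.

\begin{lem}\label{lem:weight}
Let $\sigma=\kappa$ and $\epsilon=\|\kappa\|_{L^\infty(0,1)}$. Let $n\ge1$, $n\epsilon\le1/10$ and $m_{n-1}<\infty$. Then there is a polynomial $P$ of degree less than $n$, with $|P|\le C_n\epsilon\, m_{n-1}$, such that
\begin{equation}\label{w1}
\|R_1+R_2-P\|_{L^2_{b_n}(0,1)}\le Cn\Big(\epsilon\, m_{n-1}+\sum_{j=1}^{n-1}m_jm_{n-j}\Big).
\end{equation}
Moreover, for $\ell\le1$,
\begin{equation}\label{w2}
\|R_3-\im h\|_{L^2_{b_n}(0,\ell)}\le\frac Cn\,\|h\|_{C^1(B_\ell)}\,m_{n-1}.
\end{equation}
The constant $C$ is absolute.
\end{lem}
\begin{pf}
Let $\Theta(s)=\int_0^s|\kappa|$. Hardy's inequality gives
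\begin{equation}\label{hardy}
\|\Theta\|_{L^2_{b_j}(0,1)}\le m_{j-1}/b_j\qquad(j\ge1).
\end{equation}
Since $|e-1|\le\Theta$ and $|\gamma-s|\le s\Theta$, this proves \eqref{w2}. It also handles $R_1$, because the previous proof gives $|R_1|\le C\Theta^2/s\le C\epsilon\Theta$.

For $R_2$, put $N=n-1$ and use the identity
\begin{equation}\label{geom}
\frac1{z-w}=-\sum_{j<N}\frac{z^j}{w^{j+1}}+\frac{(z/w)^N}{z-w}
\end{equation}
with $(z,w)=(\gamma(s),\gamma(t))$ and with $(z,w)=(s,t)$. We get
\begin{equation}\label{R2}
R_2=\re\Big(\sum_{j<N}d_j(e^2\gamma^j-s^j)+\sum_{j<N}(d_j-d_j^0)s^j-s^N\Psi(s)\Big),
\end{equation}
where
$$
d_j=\int_0^1\frac{\kappa\bar e}{\gamma^{j+1}}\,dt,\qquad d_j^0=\int_0^1\frac{\kappa}{t^{j+1}}\,dt,\qquad\Psi(s)=\int_0^1G(s,t)\frac{\kappa(t)}{t^N}\,dt,
$$
$$
G(s,t)=\frac{V(s,t)-1}{s-t},\qquad V(s,t)=W(s,t)\Big(\frac{\gamma(s)/s}{\gamma(t)/t}\Big)^N .
$$
The function $\gamma(s)/s$ is $\epsilon$-Lipschitz and its modulus lies in $[1-\epsilon,1]$. Since $n\epsilon\le1/10$, it follows that
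$$
|d_j|\le Cm_{j+1},\qquad|d_j-d_j^0|\le Cn\epsilon\, m_N,\qquad|\partial_sV|\le Cn\epsilon .
$$
Also $|e^2\gamma^j-s^j|\le Cns^j\Theta$. By \eqref{hardy}, the first sum in \eqref{R2} has norm at most $Cn\sum_{j<N}m_{j+1}m_{n-j-1}$.

Since $V(t,t)=1$, we have $|G|\le Cn\epsilon$. The identity
$$
t\big(G(0,t)-G(s,t)\big)=V(s,t)-V(0,t)-sG(s,t)
$$
then gives $|G(s,t)-G(0,t)|\le Cn\epsilon\min(1,s/t)$. The kernel $(t/s)^{3/4}\min(1,s/t)$ is integrable with respect to $dt/t$. Young's inequality therefore gives
$$
\|s^N(\Psi-\Psi(0))\|_{L^2_{b_n}(0,1)}\le Cn\epsilon\, m_N .
$$
Finally $|\Psi(0)|\le Cn\epsilon\, m_N$. We take $P=\re\big(\sum_{j<N}(d_j-d^0_j)s^j-\Psi(0)s^N\big)$.
\end{pf}

\section{$C^{2,a_0}$-Regularity of the Crack-Tip.}\label{sec:reg}

The regularity now follows by a bootstrap in \eqref{main}.

\begin{thm}\label{thm:reg}
At a normalized stationary crack-tip with data $(f,q)$ we have $|\kappa|\le C$ on $(0,1)$. The constant depends only on $\delta$ and on bounds for $\|\gamma\|_{C^{1,\delta}}$, $\|\nabla u\|_{L^2}$, $\|f\|_{L^\infty}$ and $\|q\|_{L^\infty}$. If moreover $q=O(s^{1/2})$, then
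$$
\kappa=c\,s^{a_0}+\tilde\sigma+q,\qquad\text{where }c\in\R,\quad\tilde\sigma\in C^{0,1/2}[0,1/2],\quad\tilde\sigma(0)=0 .
$$
\end{thm}
\begin{pf}
Consider the bound
\begin{equation}\label{boot}
|\kappa|+|\sigma|\le Cs^{d-1}\qquad\text{on }(0,1).
\end{equation}
By Lemma \ref{lem:unfold} it holds for $d=\frac34 2^{-j}$ with $j$ large. In particular $\sigma$ is bounded on $[1/2,1]$. Whenever \eqref{boot} holds, $Tq$ and $R_3$ belong to $\cC_0(0,3/4)$.

If $d<1/2$, Lemma \ref{lem:point} and integration from $s=1$ show that the right side of \eqref{main} belongs to $\cC_{2d-1}(0,3/4)$. Corollary \ref{cor:local}, with $\tau=1/4$, gives \eqref{boot} with $2d$ in place of $d$. After finitely many steps $d=3/4$. The right side then belongs to $\cC_0(0,3/4)$, and we get \eqref{boot} with $d=1$.

Now $R_1+R_2$ is Lipschitz and $R_3\in C^{0,1/2}[0,3/4]$. If $q=O(s^{1/2})$, then $Tq\in\cC_{1/2}(0,1)$. So the right side of \eqref{main} is a constant plus an element of $\cC_{1/2}(0,3/4)$. Since $a_0<1/2<a_1$, Corollary \ref{cor:local} gives the expansion.
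\end{pf}

\begin{cor}\label{cor:arcs}
Let $(u,\Gamma)$ minimize $J_\lambda$ in $\Omega$. Up to their end points in $\Omega$, the arcs of $\Gamma$ are
\begin{enumerate}
\item $C^{1,1}$ if $g\in L^\infty$;
\item $C^2$ if $g$ is continuous, and then $\kappa=cs^{a_0}+O(s^{1/2})$ at each crack-tip;
\item $C^{2,\beta}$ if $g\in C^{0,\beta}$ and $0<\beta\le a_0$. In particular they are $C^{2,a_0}$ if $\lambda=0$.
\end{enumerate}
\end{cor}
\begin{pf}
We go through the cases of Theorem \ref{known}(a). At a crack-tip we apply Theorem \ref{thm:reg}. By \eqref{q} and Lemma \ref{lem:unfold}, $q$ is continuous and $O(s^{1/2})$ in case (2), and it is $C^{0,\beta}$ in case (3).

At an interior point of an arc $\sigma$ is bounded, so the arc is $C^{1,1}$. Schauder estimates then give $\nabla u^\pm\in C^{0,1/2}$, and we conclude from $\kappa=\sigma+q$.

At a triple junction, the map $w=z^{3/2}$ sends each sector to a $C^{1,\delta'}$ domain. In the new variable the Laplacian of $u$ is $O(|w|^{-2/3})$, which lies in $L^p$ for some $p>2$. Hence the gradient in $w$ is bounded, that is, $|\nabla u|\le C|z|^{1/2}$. Thus the arcs are $C^{1,1}$. Schauder estimates on dyadic annuli give $\nabla u\in C^{0,1/2}$ in each closed sector, and we conclude as before.
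\end{pf}

Next we make the estimate linear in the distance from the model.

\begin{thm}\label{thm:eps}
There are universal $r_0,C>0$ with the following property. Let $(u,\Gamma)$ be as in Theorem \ref{known}(c), with its tip at the origin, and let
$$
E=\min_{m\in\CC}\int_{B_1}\Big|\varphi-\frac m{2\pi z}\Big|\,dx .
$$
Then $\|\kappa\|_{C^{0,a_0}[0,2r_0]}\le CE$, and $|x_2|\le CE\,x_1^{2+a_0}$ on $\Gamma\cap B_{r_0}$.
\end{thm}

\noindent{\bf Remark:} {\sl Suppose that $(u,\Gamma)$ is $\epsilon$-close to a crack-tip in the sense of \cite[Definition 1.1]{AM}. Then $E\le C\epsilon$ by the Cauchy-Schwarz inequality, and $\Gamma$ is close to a radius by \cite[Corollary 2.2]{AM}. This gives \eqref{AMest} in $B_{r_0}$ with $\alpha=a_0$.}

\medskip

\begin{pf}
By Theorems \ref{known}(c) and \ref{thm:reg}, after rescaling by a universal factor the crack-tip is normalized and $K=\|\kappa\|_{L^\infty(0,1)}\le1/10$. Integrating \eqref{dbar} over a disc gives
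$$
\oint_{|z|=|\gamma(s)|}\varphi\,dz=i\bar e(s),
$$
which is the translation identity of \cite[Section 3]{DFG}. Hence $\|\bar e-m\|_{L^1(0,1)}\le CE$ for the optimal $m$, and $|m-1|\le C(E+K)$.

By \eqref{leger}, the holomorphic function $h$ has $L^1$ norm at most $C(E+K)$. For $0<\tau\le1/4$, the Cauchy estimates and Lemma \ref{lem:point} bound the Lipschitz norm of the right side of \eqref{main} on $(0,1-\tau)$ by $C\tau^{-3}(E+K)$.

Write $F(\ell)=\|\kappa\|_{C^{0,a_0}[0,\ell]}$; this is finite by Theorem \ref{thm:reg} and interior Schauder estimates. Corollary \ref{cor:local} gives $F(1-2\tau)\le C\tau^{-C}(E+K)$. Applying this to the rescalings by $\ell$, we get
$$
F(\ell')\le C(\ell-\ell')^{-C}\big(E+\|\kappa\|_{L^\infty(0,\ell)}\big),\qquad \tfrac12\le\ell'<\ell\le1 .
$$
Interpolation for the function $\bar e-m$ gives $\|\kappa\|_{L^\infty(0,\ell)}\le tF(\ell)+Ct^{-C}E$ for $0<t<1$. Therefore $F(\ell')\le\frac12F(\ell)+C(\ell-\ell')^{-C}E$, and the usual iteration gives $F(1/2)\le CE$. The last assertion follows since $\theta(0)=\kappa(0)=0$.
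\end{pf}

\section{The Order of Vanishing at the Crack-Tip.}\label{sec:order}

In this section $f=q=0$, so that $\sigma=\kappa$ and $h$ is holomorphic.

\begin{thm}\label{thm:order}
At a stationary crack-tip, either $\kappa=0$ near $s=0$, or there are $k\ge0$ and $c\ne0$ such that
\begin{equation}\label{order}
\theta(s)=c\,s^{1+a_k}+O(s^{k+7/4}).
\end{equation}
In particular, if $\gamma$ is $C^\infty$ up to the tip, then $\Gamma$ is straight near the tip.
\end{thm}
\begin{pf}
Since $\kappa$ is bounded, $m_0<\infty$. Suppose first that $m_k<\infty=m_{k+1}$ for some $k$. This property is invariant under rescaling, so we may assume that Lemma \ref{lem:weight} applies with $n=k+1$. The right side of \eqref{main} is then a polynomial plus an element of $L^2_{b_{k+1}}(0,3/4)$. By Corollary \ref{cor:local},
$$
\kappa-\sum_{j\le k}c_js^{a_j}\in L^2_{b_{k+1}}(0,1/2).
$$
Here $c_j=0$ for $j<k$ because $m_k<\infty$, and $c_k\ne0$ because $m_{k+1}=\infty$. Integration gives \eqref{order}. The exponent $1+a_k$ is not an integer, so $\gamma$ is not $C^\infty$ in this case.

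It remains to show that $\kappa$ vanishes near $0$ if all $m_n$ are finite. We say that a normalized crack-tip has property $(H_n)$ if
$$
|\varphi|\le1/|z|\ \text{ in }B_1,\qquad[\kappa]_{C^{0,a_0}[0,1]}\le1,\qquad\|\kappa\|_{L^\infty(0,1)}\le n^{-3}.
$$

\smallskip
\noindent{\bf Claim:} {\sl Let $n$ exceed a suitable absolute constant and put $\tau=n^{-1/5}$. If $(H_n)$ holds and $m_n<\infty$, then the rescaling by $1-2\tau$ has property $(H_{2n})$.}
\smallskip

\noindent{\sl Proof of the Claim:} Put $\ell=1-\tau$, and let $v=s^{-n}\kappa$ on $(0,1)$ and $v=0$ elsewhere. Then $m_n=\|s^{-1/4}v\|_{L^2}$.

By \eqref{leger}, $\|h\|_{L^1}\le C$ on a disc of radius at least $1-n^{-3}$. Thus $|h|\le C\tau^{-2}$ in $B_{1-\tau/2}$ and $\|h\|_{C^1(B_\ell)}\le C\tau^{-3}$. The Taylor polynomial $h_n$ of $h$ of degree $n-1$ satisfies $|h-h_n|\le C\tau^{-3}(s/\ell)^n$ on $(0,\ell)$.

By \eqref{geom}, $H\kappa-s^nHv$ is a polynomial of degree less than $n$. With $P$ from Lemma \ref{lem:weight}, equation \eqref{main} therefore shows that
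\begin{equation}\label{veq}
s^nHv=T\kappa+(R_1+R_2-P)+(R_3-\im h)+\im(h-h_n)\qquad\text{on }(0,\ell),
\end{equation}
up to a polynomial of degree less than $n$. That polynomial is zero, since every term of \eqref{veq} lies in $L^2_{b_n}(0,\ell)$. For the left side this follows from Lemma \ref{lem:hilbert}.

We estimate the right side in this space. The first term is at most $Cm_n/n$, by \eqref{hardy} and $|T\kappa|\le2\Theta/s$. The second is also at most $Cm_n/n$, by \eqref{w1} and the log-convexity bound $m_jm_{n-j}\le m_0m_n\le Cn^{-3}m_n$. The third is at most $C\tau^{-3}m_n/n$ by \eqref{w2}. Altogether
\begin{equation}\label{Hv}
\|s^{-1/4}Hv\|_{L^2(0,\ell)}\le Cn^{-2/5}m_n+Cn\ell^{-n}.
\end{equation}

On $(\ell-1/n,1)$ we have $|v|\le C\ell^{-n}$. By Lemma \ref{lem:hilbert}, we may therefore replace $v$ by $v1_{(0,\ell)}$ in \eqref{Hv}. The second identity of that lemma then gives
$$
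m_n\le n^{1/4}\big\|s^{-1/4}(\ell-s)^{1/4}v\big\|_{L^2(0,\ell)}+C\ell^{-n}\le Cn^{-3/20}m_n+Cn^2\ell^{-n}.
$$
For large $n$ this means $m_n\le Cn^2\ell^{-n}$. Hence
$$
\|\kappa\|_{L^2(0,1-2\tau)}\le Cn^2\Big(\frac{1-2\tau}{1-\tau}\Big)^n\le Cn^2\exp(-n^{4/5}).
$$
Interpolating with the H\"older bound gives $|\kappa|\le(2n)^{-3}$ on $(0,1-2\tau)$. The first two conditions of $(H_n)$ are preserved under rescaling by a factor less than one. This proves the Claim.

\smallskip
Fix a large $n$. By Theorem \ref{thm:reg}, $(H_n)$ holds after a first rescaling. Apply the Claim with $n,2n,4n,\dots$. The product $r_\infty=\prod_{i\ge0}\big(1-2(2^in)^{-1/5}\big)$ is positive, and we conclude that $\kappa=0$ on $(0,r_\infty)$.
\end{pf}

We now read \eqref{main} as an equation for an unknown curve.

\begin{prop}\label{prop:exist}
For every $k\ge0$ there is a stationary crack-tip that satisfies \eqref{order} with $c\ne0$.
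\end{prop}
\begin{pf}
Constants in this proof depend on $k$. Let $\mathcal K$ be the set of real functions on $(0,\infty)$ with
$$
\|\kappa\|_*=\|\kappa\|_{\cC_{-1/4}}+\|\kappa\|_{\cC_0}+\|\kappa\|_{L^2_{b_k}(0,1)}\le A\epsilon ,
$$
where $A$ will be chosen large and then $\epsilon$ small. This set is convex, and compact for locally uniform convergence. Given $\kappa\in\mathcal K$, define $\gamma$, $R_1$, $R_2$ and $R_3$ from the restriction of $\sigma=\kappa$ to $(0,1)$ and from the holomorphic function
$$
h(z)=-i\int_1^\infty\frac{\kappa(t)}{z-t}\,dt,\qquad z\in B_1 .
$$
On $(0,1)$ we have $\im h=-\cL(\kappa1_{(1,\infty)})$. So \eqref{main}, with $q=0$, holds on $(0,1/4)$ exactly when $\cL\kappa=F(\kappa)$ there, where
$$
F(\kappa)=\zeta\cdot(R_1+R_2+R_3-\im h).
$$
All derivatives of $h$ are $O(A\epsilon)$ in $B_{1/2}$. By Lemma \ref{lem:point}, the Lipschitz norm of $F(\kappa)$ is at most $C(A\epsilon)^2$. By Lemma \ref{lem:weight}, $F(\kappa)=\zeta P+F_1$ with $|P|+\|F_1\|_{L^2_{b_{k+1}}}\le C(A\epsilon)^2$.

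The functionals $c_0,\dots,c_k$ of Proposition \ref{prop:lin} are linearly independent on $C_c^\infty(1,2)$. Choose real $\beta_j\in C_c^\infty(1,2)$ with $c_i(\beta_j)=\delta_{ij}$ for $i,j\le k$, and set
$$
\mathcal S\kappa=\cL^{-1}\Big(F(\kappa)-\sum_{j\le k}c_j(F(\kappa))\beta_j+\epsilon\beta_k\Big).
$$
Apply Proposition \ref{prop:lin} in $\cC_{-1/4}$, $\cC_0$ and $L^2_{b_{k+1}}$. It gives
$$
\mathcal S\kappa-\epsilon s^{a_k}\in L^2_{b_{k+1}},\qquad\|\mathcal S\kappa\|_*\le C\epsilon+C(A\epsilon)^2 .
$$
So $\mathcal S$ maps $\mathcal K$ into itself if $A=2C$ and $\epsilon$ is small.

If $\kappa_i\to\kappa$ in $\mathcal K$, then $F(\kappa_i)\to F(\kappa)$ boundedly and point-wise. Hence $\cL^{-1}F(\kappa_i)\to\cL^{-1}F(\kappa)$ in $L^2_{-1}$. The expansions in Proposition \ref{prop:lin} are unique and uniformly bounded, so their coefficients converge too. Since $\mathcal K$ is compact, it follows that $\mathcal S$ is continuous. The Schauder-Tychonoff theorem gives a fixed point $\kappa$. It satisfies \eqref{order} with $c\neq0$, and \eqref{neumann} on $(0,1/4)$. By Proposition \ref{prop:lin} in $\cC_{1/2}$, it is H\"older continuous on $[0,1]$ and $\kappa(0)=0$.

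Define $\varphi$ by \eqref{leger} with $\sigma=\kappa$. The Cauchy integral is bounded near $0$, so $2\pi z\varphi\to1$. Hence $\varphi$ has a holomorphic square root in a small slit disc, and we set $u=\re\int_0^z\sqrt\varphi\,dz$. The Plemelj formula gives $e^2(\varphi^--\varphi^+)=\kappa$, and \eqref{neumann} says that $e^2(\varphi^++\varphi^-)$ is real. Thus both $e^2\varphi^\pm$ are real, and they are positive near the tip. This is the Neumann condition. It also shows that $e^2\varphi^\pm=|\nabla u^\pm|^2$, so $\kappa=|\nabla u^-|^2-|\nabla u^+|^2$.
\end{pf}

\section{The Second Variation.}\label{sec:second}

We describe pairs close to the model on the fixed domain $D=\CC\setminus\Gamma_0$. Let $\xi=(p,y,\psi)$, where $p\in\CC$, $y$ is a real Lipschitz function on $[0,\infty)$ with $y(0)=0$, and $\psi$ is $W^{1,2}$ on bounded subsets of $D$. Put
$$
X_\xi(z)=p\,\zeta(|z|)+i\,y(x_1)\,\zeta(|x_2|/x_1),\qquad\Phi_\xi(z)=z+X_\xi(z),
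$$
where the second term of $X_\xi$ is zero for $x_1\le0$. If $|p|+\|y'\|_{L^\infty}$ is small, then $\Phi_\xi$ is bi-Lipschitz and preserves each square $S_\rho=(-\rho,\rho)^2$ with $\rho\ge1$. Define
$$
u_\xi=(u_0+\psi)\circ\Phi_\xi^{-1},\qquad\Gamma_\xi=\Phi_\xi(\Gamma_0).
$$
Writing $X=X_\xi$, the energy of this pair in $\Phi_\xi(U)$ is
$$
\cE_U(\xi)=\int_{U\cap D}\big|(I+DX)^{-T}\nabla(u_0+\psi)\big|^2\det(I+DX)\,dx+\int_{U\cap\Gamma_0}|1+\partial_1X|\,ds .
$$
Let $\cQ_U$ be the quadratic term in the Taylor expansion of $\cE_U$ at $\xi=0$, and let
$$
\cN_U(\xi)=\int_{U\cap D}\Big(|\nabla\psi|^2+\frac{|DX|^2}{|z|}\Big)dx+\int_{U\cap\Gamma_0}|\partial_1X|^2\,ds .
$$
We omit $U$ when $U=\CC$. By Hardy's inequality, $\cN(\xi)$ is comparable to $|p|^2+\int y'^2+\int|\nabla\psi|^2$.

The bulk integrand of $\cE_U$ is quadratic in $\nabla(u_0+\psi)$ and smooth in $DX$, and $|\nabla u_0|^2=1/(2\pi|z|)$. Hence $|\cQ_U|\le C\cN_U$ and
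\begin{equation}\label{garding}
\cQ(\xi)\ge\frac12\int|\nabla\psi|^2-C\Big(|p|^2+\int y'^2\Big).
\end{equation}
For the same reason, if $\tilde\xi=(0,\tilde y,\tilde\psi)$ and the quantities $\|\tilde y'\|_{L^\infty}$, $\||z|^{1/2}\nabla\tilde\psi\|_{L^\infty}$, $|p|$ and $\|y'\|_{L^\infty}$ are at most a small number $\eta$, then
\begin{equation}\label{taylor}
\big|\cE_U(\tilde\xi+\xi)-\cE_U(\tilde\xi)-\cE_U'(\tilde\xi)\xi-\cQ_U(\xi)\big|\le C\eta\,\cN_U(\xi).
\end{equation}
No smallness of $\psi$ is needed here.

\begin{prop}\label{prop:coercive}
There is a universal $c>0$ such that, for all compactly supported $\xi$,
$$
\cQ(\xi)+\int_{S_3\setminus S_2}\psi^2\,dx+\int_2^3y^2\,ds\ge c\,\cN(\xi).
$$
\end{prop}
\begin{pf}
We begin with variations that fix the tip.

\smallskip
\noindent{\bf Claim:} {\sl If $p=0$, then $\cQ(\xi)\ge\big(\frac12-\frac4{\pi^2}\big)\int y'^2$.}
\smallskip

\noindent{\sl Proof of the Claim:} By density we may assume that $y$ is smooth, that $\psi$ is smooth up to each side of $\Gamma_0$, and that both vanish near the origin. The set $\Gamma_{t\xi}$ is the graph of $ty$. Extending each branch smoothly across the crack, we have
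$$
u_{t\xi}=u_0+t\dot u+t^2\ddot u+O(t^3),\qquad\dot u=\psi-X\cdot\nabla u_0 .
$$
The function $|\nabla u_0|^2$ is the same on both branches, so its integral does not depend on the position of the crack. The Neumann condition gives $\int_D\nabla u_0\cdot\nabla\dot u=\int_D\nabla u_0\cdot\nabla\ddot u=0$. On the strip between $\Gamma_0$ and $\Gamma_{t\xi}$ one branch replaces the other, and $\nabla u_0^\pm=\pm(2\pi s)^{-1/2}(1,0)$. Therefore
$$
\cQ(\xi)=\int_D|\nabla\dot u|^2-\sqrt{\frac2\pi}\int_0^\infty\frac{y}{\sqrt s}\,(\dot u^++\dot u^-)'\,ds+\frac12\int_0^\infty y'^2\,ds .
$$
Let $Y(\tau)$ and $m(\tau)$ be the unitary Fourier transforms of $y/\sqrt s$ and $(\dot u^++\dot u^-)/2$ in the variable $\log s$. The map $\log z$ sends $D$ to a strip of width $2\pi$. Comparing the even part of $\dot u$ with its harmonic extension gives $\int_D|\nabla\dot u|^2\ge\int2\tau\tanh(\pi\tau)|m|^2d\tau$. Thus
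\begin{align*}
\cQ(\xi)&\ge\int\Big(2\tau\tanh(\pi\tau)|m|^2-2\sqrt{\tfrac2\pi}\,|\tau||Y||m|+\tfrac12\big(\tau^2+\tfrac14\big)|Y|^2\Big)d\tau\\
&\ge\int\Big(\tfrac12\big(\tau^2+\tfrac14\big)-\tfrac\tau\pi\coth(\pi\tau)\Big)|Y|^2\,d\tau .
\end{align*}
Since $x\coth x\le1+x^2/3$, we have
$$
\frac\tau\pi\coth(\pi\tau)\le\frac1{\pi^2}+\frac{\tau^2}3\le\frac4{\pi^2}\Big(\tau^2+\frac14\Big).
$$
As $\int y'^2=\int(\tau^2+\frac14)|Y|^2$, the Claim follows.

\smallskip
Let $\mathcal I(\xi)$ be the sum of the two integrals in the statement. Let $\mathfrak H$ be the completion of the compactly supported $\xi$ in the norm $(\cN+\mathcal I)^{1/2}$. By Theorem \ref{known}(b), $\cQ\ge0$ on $\mathfrak H$. Since $\pi^2>8$, the Claim and \eqref{garding} show that $\cQ+\mathcal I$ is coercive on the subspace $\{p=0\}$. This subspace has a two-dimensional complement which is orthogonal to it for $\cQ+\mathcal I$. So it suffices to show that $\cQ(\xi)=\mathcal I(\xi)=0$ implies $\xi=0$.

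Such a $\xi$ lies in the kernel of the bilinear form of $\cQ$. Testing with $(0,0,\psi_1)$, where $\psi_1\in C_c^\infty(D)$, gives
$$
0=\operatorname{div}\big(\nabla\psi+((\operatorname{div}X)I-DX-DX^T)\nabla u_0\big)=\Delta(\psi-X\cdot\nabla u_0)\qquad\text{in }D .
$$
This harmonic function vanishes on $S_3\setminus S_2$, so $\psi=X\cdot\nabla u_0$ in $D$. Since $|y|\le C\sqrt s$, we get $\psi=p\cdot\nabla u_0+O(1)$ near the origin. But $\psi\in W^{1,2}(S_1\cap D)\subset L^4$, which forces $p=0$. Hence $\xi=0$.
\end{pf}

\section{Minimality of Stationary Crack-Tips.}\label{sec:min}

We first record a standard compactness statement in the form we need.

\begin{lem}\label{lem:compact}
Let $v_j\in SBV(\Omega)$ minimize $J_0(w)+\int V_j|w-g_j|$ under compactly supported modifications. Assume that $V_j\ge0$ and that $v_j$, $V_j$, $g_j$ are uniformly bounded. Then the $v_j$ satisfy the hypothesis of Theorem \ref{known}(d) with a fixed $\Lambda$. Along a subsequence, $v_j\to v$ and $\nabla v_j\to\nabla v$ in $L^2_{loc}$, and $\Gamma_{v_j}\to\Gamma_v$ locally in the Hausdorff sense. If $w$ is bounded and equals $v$ outside a compact subset of an open set $U\Subset\Omega$, then
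$$
J_0(v;U)\le J_0(w;U)+\limsup_j\int V_j|w-v| .
$$
\end{lem}
\begin{pf}
Truncating a competitor gives the first assertion. By $SBV$ compactness we may assume that $v_j\to v$ in $L^2_{loc}$, and that the energy measures converge weakly. Compare $v_j$ with $\chi w+(1-\chi)v_j$, where the cut-off $\chi$ varies only in a thin shell in which $w=v$ and the limit measure is small. This gives
$$
\limsup_jJ_0(v_j;U')\le J_0(w;U)+\limsup_j\int V_j|w-v|\qquad\text{for }U'\Subset U,
$$
which implies the last assertion. Now take $w=v$. The two terms of $J_0$ are separately lower semicontinuous, so the gradients converge strongly and the length measures converge weakly. The lower density bound gives the Hausdorff convergence.
\end{pf}

\begin{thm}\label{thm:min}
Every stationary crack-tip minimizes $J_0$ in some disc centered at the tip.
\end{thm}
\begin{pf}
We may assume that $u(0)=0$ and that $b=1$ in Lemma \ref{lem:unfold}. Let $\eta>0$ be a small universal constant, to be fixed at the end. We show that $(u_r,\Gamma_r)$ is a minimizer in $S_1$ when $r$ is small. The constants $c,C$ below are universal.

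The first step is to extend $u_r$ to the plane.

\smallskip
\noindent{\bf Claim 1:} {\sl For small $r$ there is $\tilde\xi=(0,\tilde y,\tilde\psi)$, supported in $S_5$, such that $(\tilde u,\tilde\Gamma)=(u_{\tilde\xi},\Gamma_{\tilde\xi})$ equals $(u_r,\Gamma_r)$ in $S_4$ and is stationary with data $(\tilde f,\tilde q)$ supported in $S_5\setminus S_4$. As $r\to0$, the functions $\tilde y'$, $\tilde\psi$, $|z|^{1/2}\nabla\tilde\psi$, $\tilde f$ and $\tilde q$ tend to zero uniformly.}
\smallskip

\noindent{\sl Proof of Claim 1:} In $S_6$ the pair $(u_r,\Gamma_r)$ corresponds to a triple $(0,y_r,\psi_r)$. By Lemma \ref{lem:unfold}, the functions $y_r'$, $\psi_r$ and $|z|^{1/2}\nabla\psi_r$ tend to zero uniformly. Away from the origin the convergence is smooth up to each side of the crack, by Schauder estimates and the equation $\kappa=\sigma$.

Multiply $y_r$ and $\psi_r$ by smooth cut-offs that equal one near $\overline S_4$ and are supported in $S_5$. The normal derivatives of the resulting function on the two sides of its crack are compactly supported in $S_5\setminus\overline S_4$, and tend to zero in $C^\infty$. Extend them constantly along the normals. On each side, subtract the product of this extension with the signed distance and a fixed cut-off of the distance. This restores the Neumann condition and proves Claim 1.

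\smallskip
From now on $r$ is so small that the functions in Claim 1 are bounded by $\eta$. Define the penalty and its counterpart on the fixed domain by
$$
\cP_U(w)=\int_{U\setminus S_1}\frac{|w-\tilde u|}{|z|^{3/2}}\,dx,\qquad
\cZ_U(\xi)=\int_{U\setminus S_1}\frac{|\psi|}{|z|^{3/2}}\,dx+\int_{\Gamma_0\cap U\setminus S_1}\frac{|y|}{s}\,ds .
$$
For $L=2^n\ge64$, let $v=v_L$ minimize $J_0(w;S_{2L})+\cP_{\CC}(w)$ among all $SBV$ functions equal to $u_0$ outside $S_L$. By truncation and $SBV$ compactness there is a minimizer with $|v|\le2\sqrt L$ in $S_L$. Comparing $v$ with $\tilde u$ and using the minimality of $u_0$, we get
\begin{equation}\label{smallP}
\cP_{\CC}(v)\le J_0(\tilde u;S_{2L})-J_0(v;S_{2L})\le J_0(\tilde u;S_5)-J_0(u_0;S_5).
\end{equation}
The right side does not depend on $L$, and it tends to zero with $r$.

\smallskip
\noindent{\bf Claim 2:} {\sl If $r$ is small enough, independently of $L$, then $v$ can be chosen so that $(v,\Gamma_v)=(u_{\tilde\xi+\xi},\Gamma_{\tilde\xi+\xi})$ in $S_{L/2}$, where}
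\begin{equation}\label{smallxi}
|p|+\|y'\|_{L^\infty}\le\eta,\qquad|\psi|\le\eta|z|^{1/2}\quad\text{in }S_{L/2}\setminus S_1 .
\end{equation}

\noindent{\sl Proof of Claim 2:} Suppose that $|v|\le2\sqrt\rho$ in $S_\rho$ for a dyadic $\rho\in[16,L]$. The penalty scales like $J_0$, so the rescaling of $v$ by $\rho$ satisfies the hypotheses of Lemma \ref{lem:compact} in $S_1\setminus\overline S_{1/8}$. Consider any sequence $r\to0$, with arbitrary $L$ and $\rho$. By \eqref{smallP} the limit is $u_0$. Lemma \ref{lem:compact} and Theorem \ref{known}(d) show that in $S_{3/4}\setminus S_{1/4}$ the rescaled cracks are eventually graphs, which converge to $\Gamma_0$ in $C^1$. The upper energy bound and Morrey's lemma make the rescaled functions uniformly H\"older continuous on each side. So their pull-backs to $D$ converge uniformly.

For small $r$ this gives the desired description of $v$ in $S_{3\rho/4}\setminus S_{\rho/4}$. In particular $|v|\le2\sqrt{\rho/2}$ near $\partial S_{\rho/2}$. Truncating $v$ at this level inside $S_{\rho/2}$ does not increase the functional. Starting from $\rho=L$, finitely many truncations produce a minimizer with $|v|\le2\sqrt\rho$ in $S_\rho$ for all dyadic $\rho\in[16,L]$. For this minimizer the description holds in $S_{3L/4}\setminus S_4$.

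Next apply Lemma \ref{lem:compact} in $S_{16}$, again along any sequence $r\to0$ with arbitrary $L$. By \eqref{smallP}, the limit $v_\infty$ equals $u_0$ outside $S_1$. Taking $w=u_0$ in the lemma gives $J_0(v_\infty;S_2)\le J_0(u_0;S_2)$. Hence $v_\infty$, extended by $u_0$, is a minimizer in $\CC$. By Theorem \ref{known}(b), $v_\infty=u_0$.

The functions $v$ minimize $J_0$ in $S_1$. We can therefore use Theorem \ref{known}(c) near the origin and Theorem \ref{known}(d) elsewhere. It follows that $\Gamma_v\cap S_{12}$ is eventually a single arc, which converges to $\Gamma_0$ in $C^1$. Let $p$ be its tip, and write the arc as the graph of a function $\mathsf y$. Define $y$ by
$$
\tilde y(s)+y(s)=\mathsf y\big(s+\zeta(s)\re p\big)-\zeta(s)\im p .
$$
Then $y(0)=0$, and $p$ and $\|y'\|_{L^\infty}$ tend to zero. The bound on $\psi$ follows from Morrey's lemma as before. This proves Claim 2.

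\smallskip
\noindent{\bf Claim 3:} {\sl For every compactly supported $\xi$ we have $|\cE'(\tilde\xi)\xi|\le C\eta\,\cZ_{S_5}(\xi)$. Moreover, let $U=S_{\rho'}\setminus S_\rho$ with $1\le\rho<\rho'$. If $|p|$, $\|y'\|_{L^\infty}$ and $\sup_U|z|^{-1/2}|\psi|$ are less than a small universal constant, then}
\begin{equation}\label{PZ}
c\,\cZ_U(\xi)\le\cP_U(u_{\tilde\xi+\xi})\le C\cZ_U(\xi).
\end{equation}

\noindent{\sl Proof of Claim 3:} Put $\tilde\Phi=\Phi_{\tilde\xi}$, $\psi^\sharp=\psi\circ\tilde\Phi^{-1}$ and $X^\sharp=X_\xi\circ\tilde\Phi^{-1}$. Let $\gamma$, $e$ and $\varphi$ refer to $(\tilde u,\tilde\Gamma)$. In complex notation the first variation is
$$
\cE'(\tilde\xi)\xi=2\int\nabla\tilde u\cdot\nabla\psi^\sharp+\re\Big(\int\bar e\,(X^\sharp\circ\gamma)'\,ds-2\int\varphi\,\bar\partial X^\sharp\Big).
$$
Integrate by parts and use \eqref{dbar}. The two terms at the tip cancel, and we are left with
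$$
-2\int\tilde f\psi^\sharp+\re\Big(i\int\tilde q\,\bar e\,X^\sharp\,ds+4\int\tilde f\,\partial\tilde u\,X^\sharp\Big).
$$
This gives the first estimate.

For the second, put $\Phi=\Phi_{\tilde\xi+\xi}$. Then
$$
(u_{\tilde\xi+\xi}-\tilde u)\circ\Phi=\psi+\mathsf d,\qquad\mathsf d=\tilde u\circ\tilde\Phi-\tilde u\circ\Phi .
$$
In $U$ the function $\mathsf d$ vanishes unless $|x_2|\le x_1/2$. The points $\Phi(z)$ and $\tilde\Phi(z)$ lie on opposite sides of $\tilde\Gamma$ exactly when $x_2$ is between $0$ and $-y(x_1)$. Call this set $\Sigma$. The jump of $\tilde u$ is close to $2\sqrt{2x_1/\pi}$, so $|\psi+\mathsf d|$ is comparable to $\sqrt{x_1}$ on $\Sigma$. Thus the contribution of $\Sigma$ to $\cP_U$ is comparable to $\int_\rho^{\rho'}|y|\,ds/s$.

Off $\Sigma$ we have $|\mathsf d|\le C|y(x_1)|x_1^{-1/2}$. Hence both $\int_{U\setminus\Sigma}|z|^{-3/2}|\mathsf d|$ and $\int_{U\cap\Sigma}|z|^{-3/2}|\psi|$ are at most $C\int_\rho^{\rho'}|y|\,ds/s$. These bounds give \eqref{PZ}, and Claim 3 is proved.

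\smallskip
Now let $\xi$ be as in Claim 2, and put $\cA(\rho)=\cN_{S_\rho}(\xi)+\cZ_{S_\rho}(\xi)$. The last step is a hole-filling argument.

\smallskip
\noindent{\bf Claim 4:} {\sl If $\eta$ is small, $\rho\ge8$ and $\rho'=(1+\sqrt\eta)\rho\le L/2$, then $\cA(\rho)\le(\rho/\rho')^2\cA(\rho')$.}
\smallskip

\noindent{\sl Proof of Claim 4:} Let $\chi$ be the piecewise linear function of $\max(|x_1|,|x_2|)$ that equals $1$ in $S_\rho$ and $0$ outside $U=S_{\rho'}$. Split $\xi=\xi_1+\xi_2$, where $\xi_1=(p,\chi y,\chi\psi)$. Put $\mathcal D=\cA(\rho')-\cA(\rho)$ and $A=U\setminus S_\rho$. By \eqref{smallxi},
$$
\int_A\frac{\psi^2}{|z|^2}\,dx+\int_\rho^{\rho'}\frac{y^2}{s^2}\,ds\le\eta\,\cZ_A(\xi).
$$
Since $|\nabla\chi|\le1/(\sqrt\eta\rho)$, it follows that $\cN_A(\xi_1)+\cN_A(\xi_2)\le C\mathcal D$. Also $(1-\chi)y$ has slope at most $C\sqrt\eta$.

The function $u_{\tilde\xi+\xi_2}$ is a competitor for $v$ in $U$. By \eqref{PZ},
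$$
\cE_U(\tilde\xi+\xi)+c\,\cZ_{S_\rho}(\xi)\le\cE_U(\tilde\xi+\xi_2)+C\mathcal D .
$$
Expand both energies by \eqref{taylor}. In $S_\rho$ we have $\xi=\xi_1$ and $\xi_2=0$, and all quadratic terms in $A$ are at most $C\mathcal D$. We obtain
$$
\cE'(\tilde\xi)\xi_1+\cQ(\xi_1)+c\,\cZ_{S_\rho}(\xi)\le C\eta\,\cN_{S_\rho}(\xi)+C\mathcal D .
$$
By Claim 3 the first term is at least $-C\eta\cZ_{S_\rho}(\xi)$. By Proposition \ref{prop:coercive} and \eqref{smallxi}, the second is at least $c\,\cN_{S_\rho}(\xi)-C\eta\cZ_{S_\rho}(\xi)$. For small $\eta$ we conclude that $\cA(\rho)\le C_0\mathcal D$, with $C_0$ independent of $\eta$. That is, $\cA(\rho)\le\frac{C_0}{C_0+1}\cA(\rho')$. We fix $\eta$ so small that $\frac{C_0}{C_0+1}\le(1+\sqrt\eta)^{-2}$. This proves Claim 4.

\smallskip
Since $J_0(v;S_{2L})\le J_0(\tilde u;S_{2L})\le CL$, the bounds \eqref{smallxi} give $\cA(L/2)\le CL$. Iterating Claim 4, we find that $\cA(8)\le C/L$. Now keep $r$ fixed and let $L\to\infty$. Then $p\to0$, $y\to0$ uniformly on $[0,8]$, and $\psi\to0$ in $W^{1,2}(S_8\cap D)$. Hence $v_L\to u_r$ in $L^2(S_1)$. The $v_L$ are uniformly bounded minimizers of $J_0$ in $S_1$. By Lemma \ref{lem:compact}, $u_r$ is a minimizer there too.
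\end{pf}

\begin{cor}\label{cor:examples}
For every $k\ge0$ there is a minimizer of $J_0$ in $B_1$ whose discontinuity set is a single arc from the origin to $\partial B_1$, of the form $x_2=c\,x_1^{2+a_k}(1+o(1))$ with $c\ne0$. For $k=0$ this arc is not $C^{2,\alpha}$ at the tip for any $\alpha>a_0$, even in the point-wise sense.
\end{cor}
\begin{pf}
Apply Theorem \ref{thm:min} to the crack-tip of Proposition \ref{prop:exist}, rescale, and integrate \eqref{order}.
\end{pf}

\appendix

\section{Analysis of the Linearized Operator.}

Combining the kernels of $H$ and $T$ gives
$$
\cL f(s)=\pv\int_0^\infty\frac{\min(1,t^2/s^2)}{s-t}\,f(t)\,dt,
$$
which is a convolution in $\log s$. For $-1<\re a<0$ we have the classical formula $Hs^a=\pi\cot(\pi a)s^a$. Hence $\cL s^a=M(a)s^a$, where
\begin{equation}\label{M}
M(a)=\pi\cot(\pi a)-\frac1{a+1}-\frac1{a+2}=\sum_{n=0}^\infty\Big(\frac1{a-n}+\frac1{a+3+n}\Big).
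\end{equation}
By analytic continuation this holds for $-3<\re a<0$. So $\cL$ acts as multiplication by $M$ on the Mellin transform $\hat f(a)=\int_0^\infty f(s)s^{-a-1}ds$.

\begin{lem}\label{lem:zeros}
The zeros of $M$ are real and simple. They are $-3/2$ and one point $a_k\in(k,k+1/2)$ for each integer $k\ge0$. The operator $\cL$ is an isomorphism of $L^2_{-1}$.
\end{lem}
\begin{pf}
The series in \eqref{M} shows that $\im M(a)$ and $\im a$ have opposite signs, and that $M'<0$ on the real line. So there is exactly one zero between consecutive poles, and there are no others. The poles are $0,1,2,\dots$ and $-3,-4,\dots$. We have $M(-3/2)=0$ and $M(k+1/2)<0$.

In any vertical strip, $M(a)=\mp i\pi+O(1/|a|)$ as $\im a\to\pm\infty$. Thus $M$ and $1/M$ are bounded on the line $\re a=-1$, and Plancherel's theorem gives the last assertion.
\end{pf}

In the next two statements $b>-1$ is not one of the $a_k$, $Y_b$ is either $L^2_b$ or $\cC_b$, and $P$ is a polynomial. Constants depend on $b$ and on the degree of $P$.

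\begin{prop}\label{prop:lin}
Let $F=\zeta P+f$ with $f\in Y_b\cap L^2_{-1}$. Then
$$
\cL^{-1}F=\sum_{a_k<b}c_k(F)s^{a_k}+\tilde\sigma,\qquad
\sum_{a_k<b}|c_k(F)|+\|\tilde\sigma\|_{Y_b}\le C\big(|P|+\|f\|_{Y_b}+\|f\|_{L^2_{-1}}\big).
$$
For $F\in C_c^\infty(0,\infty)$ we have $c_k(F)=-\hat F(a_k)/M'(a_k)$.
\end{prop}
\begin{pf}
In the formula
$$
\cL^{-1}F=\frac1{2\pi i}\int_{\re a=-1}\frac{\hat F(a)}{M(a)}\,s^a\,da
$$
we move the line of integration to $\re a=b$. The residues at the $a_k$ give the sum.

The transform of $\zeta s^j$ is $(a-j)^{-1}\int\zeta's^{j-a}ds$. It decreases rapidly on vertical lines, and its pole is cancelled by the pole of $M$ at $j$. This settles the term $\zeta P$.

If $f\in L^2_b\cap L^2_{-1}$, then $\hat f$ is holomorphic in the strip between the two lines, and bounded in $L^2$ on vertical lines. The assertion follows from Plancherel's theorem.

If $f\in\cC_b\cap L^2_{-1}$, then $f\in L^2_{b'}$ for $-1<b'<b$. Move the line to a $b'$ so close to $b$ that $M$ has no zero in $[b',b]$. The remainder is the convolution of $f$, in $\log s$, with a distribution which is the same for all lines in $[b',b]$. After multiplication by $s^{-b}$, this convolution is the Fourier multiplier $1/M(b+i\tau)$. That is a symbol of order zero, so it is bounded on $C^{0,1/2}(\R)$; see \cite[Chapter VI, \S5.3]{S}.
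\end{pf}

\begin{cor}\label{cor:local}
Let $0<\tau\le1/4$, and let $\sigma\in L^1\cap L^2_{-1}$ vanish on $(1,\infty)$. Suppose that $\cL\sigma=P+f$ on $(0,1-\tau)$, with $f\in Y_b(0,1-\tau)$. Then $\sigma=\sum_{a_k<b}c_ks^{a_k}+\tilde\sigma$, where
$$
\sum_{a_k<b}|c_k|+\|\tilde\sigma\|_{Y_b(0,1-2\tau)}\le C\tau^{-2}\big(|P|+\|f\|_{Y_b(0,1-\tau)}+\|\sigma\|_{L^1}\big).
$$
\end{cor}
\begin{pf}
Let $\chi$ be a standard cut-off that equals one on $[0,1-2\tau]$ and is supported in $[0,1-\tau)$. Then
$$
\cL(\chi\sigma)=\chi(P+f)+\int_0^1\frac{\chi(t)-\chi(s)}{s-t}\min(1,t^2/s^2)\,\sigma(t)\,dt .
$$
The integral is analytic on $[0,1/4]$, where only $t\ge1/2$ contributes. It is Lipschitz on $[1/4,2]$. For $s\ge2$ it is $O(s^{-3})$, with derivative $O(s^{-4})$. All these bounds are of size $C\tau^{-2}\|\sigma\|_{L^1}$. After subtracting a Taylor polynomial at $0$, we can apply Proposition \ref{prop:lin}.
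\end{pf}

We end with two classical identities for the Hilbert transform.

\begin{lem}\label{lem:hilbert}
We have $\|s^{-1/4}Hv\|_{L^2(0,\infty)}=\pi\|s^{-1/4}v\|_{L^2(0,\infty)}$. If $v$ vanishes outside $(0,\ell)$, then also
$$
\big\|s^{-1/4}(\ell-s)^{1/4}Hv\big\|_{L^2(0,\ell)}=\pi\big\|s^{-1/4}(\ell-s)^{1/4}v\big\|_{L^2(0,\ell)} .
$$
\end{lem}
\begin{pf}
The first identity holds because $|\cot(\pi a)|=1$ on the line $\re a=-1/4$. For the second we may take $\ell=1$. Put $s=x/(1+x)$ and $w(x)=v(s)/(1+x)$. Then $Hw(x)=Hv(s)/(1+x)$, and the first identity for $w$ is the second identity for $v$.
\end{pf}

\end{document}
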